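\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathcal{D}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{Detecting sound-hard and impedance obstacles\\ by finitely many plane waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider inverse acoustic scattering, at a fixed wave number, by an obstacle which is sound-hard or has an unknown impedance. Under a priori bounds on size and smoothness, we prove that finitely many incident plane waves determine the obstacle and the impedance, with logarithmic stability. The number of waves grows at most polynomially with the wave number.
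\end{abstract}

\section{Introduction}
We study the determination of an obstacle $D\subset\R^n$, $n\ge2$, and of a coefficient $\lambda$ in the scattering problem
\begin{equation}\label{P}
\left\{\begin{array}{ll}
\Delta u+k^2u=0, & \text{in } \R^n\setminus\overline D,\\[2pt]
\partial_\nu u+\lambda u=0, & \text{on } \partial D,\\[2pt]
u-e^{ikd\cdot x} & \text{is radiating.}
\end{array}\right.
\end{equation}
Here $k>0$ is the wave number, $d\in S^{n-1}$ is the direction of the incident wave, $\nu$ is the outer normal to $D$, and $\lambda$ is the surface impedance. The case $\lambda=0$ describes a sound-hard, that is rigid, body. The inverse problem is to recover $D$ and $\lambda$ from the far field patterns of the scattered waves, when $k$ is fixed and $d$ ranges over a \emph{finite} set $\D$.

For sound-soft obstacles, where $u=0$ on $\partial D$, Colton and Sleeman \cite{CS} showed that finitely many directions suffice once the size of $D$ is bounded. They follow an argument of Schiffer. If two obstacles give the same data, the total fields are Dirichlet eigenfunctions of a region lying between them, and domain monotonicity bounds the multiplicity of the eigenvalue $k^2$. This argument breaks down for \eqref{P}, see \cite[Section 5.1]{CK}. Neumann eigenvalues are not monotone, and the region may have cusps and thin necks however smooth the two obstacles are. As far as we know, it has remained open whether finitely many directions determine a general smooth sound-hard or impedance obstacle, even under a priori bounds.

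We give a positive answer, assuming bounds on the size of $D$, on the radius $r_0$ of the balls that can roll on either side of $\partial D$, and on the Lipschitz norm of $\lambda$. We prove that any sufficiently fine net $\D$ of directions determines $D$ and $\lambda$. Such a net can be chosen with
\[
\#\D\le C(2+k)^{A},
\]
where $A$ depends on $n$ only. An error $\eps$ on the data gives an error of order $|\log\eps|^{-\theta}$ on both unknowns (Theorem \ref{T2}). In the plane, uniqueness holds for \emph{any} sufficiently large set of directions. In $\R^3$, one wave determines a sound-hard obstacle when $k$ is small. Unlike the bound of \cite{CS}, ours depends on $r_0$, and we do not know whether this dependence can be removed.

The scheme comes from the work of Alessandrini and Sincich \cite{AS} on nonlinear corrosion. They use one estimate of propagation of smallness for two purposes: to bound the oscillation of the potential on the hidden boundary from below, and to carry the measurements to that boundary. The lower bound then lets them read off the boundary law. In our problem the quantities to be bounded from below are the Wronskians
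\[
[u,u']=u\nabla u'-u'\nabla u
\]
of pairs of total fields. They are divergence free, and they are tangent to $\partial D$ whatever $\lambda$ is. Theorem \ref{T1} shows that finitely many waves produce Wronskians in every direction away from $D$. It also gives a vector field, built from Wronskians, which has positive divergence near $D$. If a second obstacle has the same data, this field has no flux through the boundary of the region between the two. That region therefore has zero volume, and no eigenvalues have to be counted.

When \emph{all} incident directions are available, uniqueness for \eqref{P} is known, see Kirsch and Kress \cite{KK} and \cite{CK}. Potthast \cite{Po} showed that finitely many directions determine an obstacle up to a prescribed positive error. Exact uniqueness with few waves is known for special shapes, such as polyhedra \cite{LZ,EY,LPRX} and nowhere analytic boundaries \cite{HNS}. For the impedance of a known obstacle we refer to Sincich \cite{Si1}, and for recent results on finite dimensional classes of unknowns to \cite{ASS}. For the Laplace equation, two measurements determine a Robin boundary \cite{Ba,PP,Si2}. The use of the quotient of two solutions, hence of their Wronskian, comes from those papers. They rely on a positive solution, which the Helmholtz equation does not in general provide. We also borrow the duality approach to quantitative Runge approximation from R\"uland and Salo \cite{RS}, its use in enforcing nonvanishing constraints from hybrid imaging \cite{AC}, and the comparison of two nearby boundaries from \cite{ABRV}.

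\subsection{Plan of the paper}
Section 2 contains the hypotheses and the statements. In Section 3 we prove an estimate of propagation of smallness with explicit dependence on $k$ (Proposition \ref{small}). We deduce a bound for the direct problem (Lemma \ref{direct}) and an approximation result (Proposition \ref{runge}), and then prove Theorem \ref{T1}. In Section 4 we apply the same estimate to two obstacles (Proposition \ref{bdry}), establish a flux inequality (Lemma \ref{flux}), and prove the remaining results.

\section{Main assumptions and results}
\subsection{Preliminaries}
\noindent{\it A priori information on the obstacle}
\medskip

We write $B_r(x)$ for the open ball of radius $r$ and centre $x$, and $B_r=B_r(0)$. We choose the unit of length so that $D\subset B_1$. We assume that $D$ is a nonempty open set of class $C^{1,1}$ and that $G=\R^n\setminus\overline D$ is connected. We also assume that every point of $\partial D$ is touched by a ball of radius $r_0$ contained in $D$ and by one contained in $G$.

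Let $s$ be the signed distance from $\partial D$, positive in $G$. It is $1$-Lipschitz. Every point with $|s|<r_0$ has the form $x+t\nu(x)$ with $x\in\partial D$ and $|t|<r_0$, and
\[
s(x+t\nu(x))=t,\qquad \nabla s(x+t\nu(x))=\nu(x).
\]
Moreover $|\nabla^2s|\le2/r_0$ where $|s|\le r_0/2$, and $\{0<s<t\}$ has volume at most $Ct$ for $t\le r_0$. For $0<t<r_0$, pushing along the normals retracts $G$ onto $\{s\ge t\}$. Hence $\{s\ge t\}$ is path connected.

\medskip
\noindent{\it A priori information on the wave number and on the impedance}
\medskip

We fix $k_0>0$, take $k\ge k_0$, and set $\kappa=2+k$. The impedance is the restriction to $\partial D$ of a complex valued function with
\[
\|\lambda\|_{C^{0,1}(\R^n)}\le L\kappa,\qquad \Im\lambda\ge0\ \text{ on }\partial D .
\]
A pair $(D,\lambda)$ with all the above properties is called \emph{admissible}.

The \emph{a priori data} are $n,r_0,L,k_0$. The positive constants $C,c$ depend only on them, and the positive exponents $A,\theta$ depend only on $n$. We write $E$ for any quantity of the form $\exp(C\kappa^A)$. All of these may change from line to line.

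\medskip
\noindent{\it The direct problem}
\medskip

A solution $w$ of the Helmholtz equation near infinity is radiating if it satisfies the Sommerfeld condition. Its far field pattern is defined by
\[
w(x)=|x|^{\frac{1-n}2}e^{ik|x|}\big(w^\infty(x/|x|)+O(|x|^{-1})\big).
\]
Set $p=2n$. For $g\in C^{0,1}(\partial D)$ there is a unique radiating solution $w\in W^{2,p}_{\rm loc}(\overline G)$ with $\partial_\nu w+\lambda w=g$ on $\partial D$, see \cite{CK} and \cite[Chapter 2]{Gr}.

We shall use the scaled form of the local $W^{2,p}$ estimate. Let $x\in\overline G$ and $0<\rho\le r_0/\kappa$. If $(\Delta+k^2)z=F$ in $G\cap B_\rho(x)$ and $\partial_\nu z+\lambda z=g$ on $\partial D\cap B_\rho(x)$, then
\begin{equation}\label{ell}
\|z\|_\infty+\rho\|\nabla z\|_\infty+\rho^{\frac32}[\nabla z]_{C^{0,1/2}}
\le C\big(\rho^{-\frac12}\|z\|_{L^p}+\rho^{\frac32}\|F\|_{L^p}+\rho\|g\|_{C^{0,1}}\big).
\end{equation}
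The left side is taken in $G\cap B_{\rho/2}(x)$ and the right side within $B_\rho(x)$. This constant does not depend on $k_0$.

We write $u(\cdot;d)$ for the solution of \eqref{P}, and $u^\infty(\cdot;d)$ for the far field pattern of $u(\cdot;d)-e^{ikd\cdot x}$.

\medskip
\noindent{\it The incident directions}
\medskip

A finite set $\D\subset S^{n-1}$ is \emph{$m$-dense} if every unit vector is within geodesic distance $1/(2m)$ of $\D$. There are $m$-dense sets with at most $Cm^{n-1}$ elements. A \emph{combination of size $M$} is a function
\[
u=\sum_{d\in\D}c_d\,u(\cdot;d),\qquad \sum_{d\in\D}|c_d|\le M .
\]
For any two combinations $u,u'$ we have
\begin{equation}\label{wr}
\dv[u,u']=0\ \text{ in }G,\qquad [u,u']\cdot\nu=0\ \text{ on }\partial D .
\end{equation}
The dot always denotes the bilinear product.

\subsection{Main theorems}
\begin{theorem}[Lower bound for the Wronskians]\label{T1}
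There are $m_0=\lceil C\kappa^A\rceil$ and $h=c\kappa^{-8}\le r_0/64$ such that the following holds for every $m_0$-dense set $\D$ and every admissible pair.
\begin{itemize}
\item[(a)] There are combinations $u_0,\dots,u_n$ of size $E$ such that $|u_0|\ge\frac12$ on $\partial D$ and
\[
\Re\sum_{j=1}^n[u_0,u_j]\cdot e_j\ge\frac12\qquad\text{in }\{0\le s\le h\}.
\]
\item[(b)] For every $x\in\overline B_1$ with $s(x)\ge h$ and every $\xi\in S^{n-1}$, there are combinations $u,u'$ of size $E$ such that $\Re\,[u,u'](x)\cdot\xi\ge\frac12$.
\end{itemize}
\end{theorem}

\begin{theorem}[Stability for the obstacle and the impedance]\label{T2}
Let $\D$ be $m_0$-dense and let $(D_1,\lambda_1)$, $(D_2,\lambda_2)$ be admissible. If $0<\eps<1$ and
\begin{equation}\label{data}
\|u_1^\infty(\cdot;d)-u_2^\infty(\cdot;d)\|_{L^2(S^{n-1})}\le\eps\qquad\text{for every }d\in\D,
\end{equation}
then, $d_H$ being the Hausdorff distance,
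\[
d_H(\partial D_1,\partial D_2)+\|\lambda_1-\lambda_2\|_{L^\infty(\partial D_1\cup\partial D_2)}
\le \exp(C\kappa^A)\,|\log\eps|^{-\theta}.
\]
\end{theorem}

\begin{corollary}[Uniqueness]\label{C}
There is a set of at most $C\kappa^A$ directions whose far field patterns determine $D$ and $\lambda|_{\partial D}$ among all admissible pairs. If $n=2$, there are $C,A$ such that every set of at least $C\kappa^A$ distinct directions has this property.
\end{corollary}

\begin{theorem}[One wave at low frequency]\label{T3}
Let $n=3$ and $\lambda=0$. There is $k_1>0$, depending only on $r_0$, such that for $0<k\le k_1$ and any $d\in S^2$ the pattern $u^\infty(\cdot;d)$ determines $D$ among admissible obstacles.
\end{theorem}

\section{The lower bound for the Wronskians}
Let $O$ be an open set whose complement is nonempty and contained in $\overline B_2$, and set $\delta_O(z)=\dist(z,\R^n\setminus O)$. An \emph{$(h,\varrho)$-path to $y$} is a rectifiable path in $\overline B_4$, from $\partial B_4$ to $y$, along which
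\[
\delta_O\ge h\qquad\text{and}\qquad \int\frac{|dz|}{\delta_O(z)}\le\varrho .
\]

\begin{proposition}[Propagation of smallness from infinity]\label{small}
Let $0<h\le1$ and let $w$ be a radiating solution of $\Delta w+k^2w=0$ in $O$. Suppose that $|w|\le1$ where $\delta_O\ge h/2$, and that $\|w^\infty\|_{L^2}\le\eps<1$. Put $\sigma=|\log\eps|^{1/2}$. Then
\begin{equation}\label{far}
|w|\le e^{C\kappa-c\sigma}\qquad\text{in }\{|x|\ge3\}.
\end{equation}
If there is an $(h,\varrho)$-path to $y$, then
\begin{equation}\label{near}
|w(y)|+h|\nabla w(y)|\le\exp\big(C\kappa-c\,e^{-A\varrho}\sigma\big).
\end{equation}
\end{proposition}

\begin{proof}
The first part is a variant of an argument of Isakov \cite{Is}. Let $w_l(r)$ be the projection of $w(r\,\cdot)$ on the spherical harmonics of degree $l$, and let $\|\cdot\|$ be the norm of $L^2(S^{n-1})$. With $\mu=l+\frac n2-1$,
\begin{equation}\label{hankel}
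r^{n-1}\|w_l(r)\|^2=\frac{\pi kr}{2}\,|H^{(1)}_\mu(kr)|^2\,\|w_l^\infty\|^2 .
\end{equation}
The function $t|H_\mu^{(1)}(t)|^2$ is nonincreasing for $\mu\ge\frac12$. For $\mu=0$ it lies between two positive constants on $[k_0,\infty)$, see \cite[\S13.74]{Wa}. Since $|H^{(1)}_\mu(k_0)|\le(C(1+l))^{l+n}$, the components of degree $l\le\sigma$ at $r=11/4$ have total norm at most
\[
e^{-\sigma^2}(C(1+\sigma))^{\sigma+n}\le Ce^{-\sigma}.
\]
For $l\ge10\kappa$, the function $Y(r)=\|w_l(r)\|^2$ is bounded by $|S^{n-1}|$ on $[\frac52,3]$, and there
\[
Y''+\frac{n-1}rY'\ge2\Big(\frac{l(l+n-2)}{r^2}-k^2\Big)Y\ge\frac{l^2}5Y .
\]
Comparison with a multiple of $e^{-cl(r-5/2)}+e^{-cl(3-r)}$ gives $Y(11/4)\le Ce^{-cl/4}$. Thus $\|w(\frac{11}4\,\cdot)\|\le Ce^{-c\sigma}$ if $\sigma\ge10\kappa$. For smaller $\sigma$ the bound $e^{C\kappa-c\sigma}$ is trivial. By \eqref{hankel}, we get $r^{(n-1)/2}\|w(r\,\cdot)\|\le e^{C\kappa-c\sigma}$ for all $r\ge11/4$. Interior estimates now give \eqref{far}.

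The function $e^{kt}w(x)$ is harmonic in $n+1$ variables. By the three spheres inequality \cite{KM}, there is $\tau=\tau(n)\in(0,1)$ such that, if $\rho\le1$ and $|w|\le1$ in $B_{8\rho}(z)\subset O$, then
\[
\sup_{B_{2\rho}(z)}|w|\le e^{C\kappa}\Big(\sup_{B_\rho(z)}|w|\Big)^\tau .
\]
Cut the path at points $z_0\in\partial B_4,z_1,\dots,z_J=y$, with $J\le100\varrho+1$, so that $\int|dz|/\delta_O\le1/100$ on each piece. Then $|z_{j+1}-z_j|\le\delta_O(z_j)/64$. With $\rho_j=\delta_O(z_j)/16$ we have $B_{\rho_{j+1}}(z_{j+1})\subset B_{2\rho_j}(z_j)$, and $\delta_O\ge h/2$ in $B_{8\rho_j}(z_j)$. The first ball lies in $\{|x|\ge3\}$. Iterating from \eqref{far}, we find $|w|\le\exp(C\kappa-c\tau^J\sigma)$ in $B_{\rho_J}(y)$. Since $\rho_J\ge h/16$, the interior gradient estimate gives \eqref{near}.
\end{proof}

\begin{lemma}[Existence of paths]\label{paths}
{\rm(a)} If $y\in B_4$ is joined to $\partial B_4$ by a path on which $\delta_O\ge t$, with $t\le1$, then there is a $(t/2,Ct^{-n})$-path to $y$.

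{\rm(b)} Let $0<h\le r_0/8$. There is an $(h/4,\,C+4\log(1/h))$-path to $y$ in each of the following cases:
\begin{enumerate}
\item[1.] $O=G$, $y\in B_4$ and $s(y)\ge h$;
\item[2.] $O=\{s>h\}$ and $2h\le s(y)\le3h$;
\item[3.] $O=G\setminus\{x\}$, where $x\in\overline B_1$, $s(x)\ge h$ and $h/4\le|y-x|\le h/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Stop the given path when it first meets $\partial B_4$. It is covered by at most $Ct^{-n}$ balls of radius $t/4$ centred on it. Take a polygonal line through the centres of successive overlapping balls, using each centre at most once.

(b) In case 1, if $s(y)<r_0/2$, follow the normal from $y$ to the level $s=r_0/2$. Then apply (a), using the connectedness of $\{s\ge r_0/2\}$. On the resulting path $s\ge h$, and $\int|dz|/s\le C+\log(1/h)$.

In case 2 the same construction gives a path on which $s\ge2h$, so that $\delta_O\ge s/2$.

In case 3, follow the path of case 1 towards $x$ until $|z-x|=s(x)/2$ for the first time. On this part $s(z)\le3|z-x|$, so that $\delta_O\ge s/3$. Then move along the sphere $|z-x|=s(x)/2$, and radially inwards to $y$. On these two parts $\delta_O=|z-x|$, and they add at most $\pi+\log(4/h)$ to the integral.
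\end{proof}

The next lemma is a crude form of Burq's exponential resolvent bound \cite{Bu}, which is uniform over admissible pairs.

\begin{lemma}[Bound for the direct problem]\label{direct}
The radiating solution with $\partial_\nu w+\lambda w=g$ on $\partial D$ satisfies
\[
\|w\|_{C^{1,1/2}(\overline G)}\le E\,\|g\|_{C^{0,1}(\partial D)} .
\]
In particular, combinations of size $E$ are bounded by $E$ in $C^{1,1/2}(\overline G)$.
\end{lemma}

\begin{proof}
Normalize $\sup_G|w|=1$ and put $\gamma=\|g\|_{C^{0,1}}$. By \eqref{ell}, $\|w\|_{C^{1,1/2}}\le C\kappa^2(1+\gamma)$. So it is enough to show that $\gamma\ge1/E$, and we may assume that $\gamma$ is smaller than a constant $c$. Green's formula and $\Im\lambda\ge0$ give
\[
k\|w^\infty\|_{L^2}^2=\Im\int_{\partial D}\overline w\,\partial_\nu w\le\Im\int_{\partial D}\overline w\,g\le C\gamma .
\]
Since $|\nabla w|\le C\kappa^2$, there is a point $y$ with $s(y)\ge c\kappa^{-2}$ and $|w(y)|\ge\frac12$. Proposition \ref{small} and case 1 of Lemma \ref{paths} yield
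\[
\tfrac12\le\exp\big(C\kappa-c\kappa^{-A}|\log(C\gamma)|^{1/2}\big).
\]
Hence $\gamma\ge1/E$.
\end{proof}

For a compact set $K\subset\overline G$ we write $\|v\|_K=\sup_K(|v|+|\nabla v|)$.

\begin{proposition}[Approximation by finitely many waves]\label{runge}
Let $0<h\le r_0/8$, and let $K,\Sigma$ be given by either
\begin{itemize}
\item[(i)] $K=\{0\le s\le h\}$ and $\Sigma=\{2h\le s\le3h\}$, or
\item[(ii)] $K=\{x\}$ and $\Sigma=\{h/4\le|y-x|\le h/2\}$, where $x\in\overline B_1$ and $s(x)\ge h$.
\end{itemize}
Let $v\in W^{2,p}(G)$ have bounded support. Suppose that $\partial_\nu v+\lambda v=0$ on $\partial D$, and that $f=(\Delta+k^2)v$ is supported in $\Sigma$. Let $\eta>0$ and
\[
Q\ge\max\{\kappa,\ h^{-1},\ \eta^{-1},\ \|f\|_{L^1},\ \|v\|_K\}.
\]
There is an integer $m=\lceil CQ^A\rceil$ such that, if $\D$ is $m$-dense, some combination $u$ of size $Qe^m$ satisfies $\|u-v\|_K\le\eta$.
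\end{proposition}

\begin{proof}
Let $\ell$ be a linear functional of norm one with respect to $\|\cdot\|_K$, and set
\[
F(d)=\ell(u(\cdot;d)),\qquad \beta=\max_{d\in\D}|F(d)| .
\]
The set of combinations of size $Qe^m$ is compact, convex and balanced. By the Hahn--Banach separation theorem, it is enough to prove that, for every such $\ell$,
\begin{equation}\label{dual}
|\ell(v)|\le\eta+Qe^m\beta .
\end{equation}
This is obvious if $\beta\ge e^{-m}$. We therefore assume $\beta<e^{-m}$.

For $\psi$ of class $C^2$ near $K\cup\partial D$, let $S\psi$ be the radiating solution with boundary datum $g=-(\partial_\nu\psi+\lambda\psi)$. Set $\Lambda(\psi)=\ell(\psi+S\psi)$. By Lemma \ref{direct},
\begin{equation}\label{Lam}
|\Lambda(\psi)|\le E\sup_{K\cup\partial D}\big(|\psi|+|\nabla\psi|+|\nabla^2\psi|\big),
\end{equation}
and $F(d)=\Lambda(e^{ikd\cdot x})$.

We first show that $F$ is small on the whole sphere. Let $m\ge20\kappa$, and let $P(d)$ be obtained from $F(d)$ by replacing the exponential with its Taylor polynomial of degree $m$. Since $K\cup\partial D\subset B_2$,
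\[
|F-P|\le E\sum_{j\ge m-1}\frac{(2k)^j}{j!}\le Ee^{-m}\qquad\text{on }S^{n-1}.
\]
On every great circle $P$ is a trigonometric polynomial of degree at most $m$. Bernstein's inequality and the density of $\D$ give $\sup|P|\le2\max_\D|P|$. Therefore
\begin{equation}\label{sample}
\sup_{S^{n-1}}|F|\le Ee^{-m}.
\end{equation}

Let $\Phi$ be the radiating fundamental solution, $(\Delta+k^2)\Phi=-\delta$. In $O=G\setminus K$ define
\[
w(y)=\Lambda(\Phi(\cdot-y)).
\]
This is a radiating solution in $O$, and $w^\infty(\hat y)=c_nk^{(n-3)/2}F(-\hat y)$ for a dimensional constant $c_n$. By \eqref{Lam} and \eqref{sample}, there is $M=\exp(CQ^A)$, independent of $m$, such that
\[
|w|\le M\ \text{ where }\delta_O\ge h/8,\qquad \|w^\infty\|_{L^2}\le Me^{-m}.
\]
Apply Proposition \ref{small} to $w/M$, along the paths of cases 2 and 3 of Lemma \ref{paths}. We obtain
\[
\sup_\Sigma|w|\le M\exp\big(C\kappa-cQ^{-A}\sqrt m\big).
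\]

Finally, let $V=-\Phi*f$. The functions $v$ and $V+SV$ are both radiating and solve the same boundary value problem in $G$, so they coincide. Hence
\[
|\ell(v)|=|\Lambda(V)|=\Big|\int_\Sigma fw\Big|\le QM\exp\big(C\kappa-cQ^{-A}\sqrt m\big).
\]
The right side is at most $1/(2Q)\le\eta/2$ when $m$ is a sufficiently large multiple of a sufficiently large power of $Q$. This proves \eqref{dual}.
\end{proof}

\begin{lemma}[Solutions in a thin layer]\label{layer}
Let $0<h\le c/\kappa$, $\Omega=\{0<s<4h\}$ and $F\in L^p(\Omega)$. There is $z\in W^{2,p}(\Omega)$ with $(\Delta+k^2)z=F$ in $\Omega$ and $\partial_\nu z+\lambda z=0$ on $\partial D$, such that
\[
|z|+|\nabla z|\le Ch^{1/2}\|F\|_{L^p(\Omega)}\qquad\text{in }\{0\le s\le3h\}.
\]
\end{lemma}

\begin{proof}
Integration along the normals shows that, if $\psi\in H^1(\Omega)$ vanishes on $\{s=4h\}$, then
\begin{equation}\label{poin}
h^{-2}\int_\Omega|\psi|^2+h^{-1}\int_{\partial D}|\psi|^2\le C\int_\Omega|\nabla\psi|^2 .
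\end{equation}
For $h\le c/\kappa$, the problem with the additional condition $z=0$ on $\{s=4h\}$ is therefore coercive. It has a solution, which belongs to $W^{2,p}(\Omega)$. Test the equation with $|z|^{p-2}\overline z$ and take real parts. This gives
\[
c\int_\Omega\big|\nabla|z|^{p/2}\big|^2\le k^2\int_\Omega|z|^p+L\kappa\int_{\partial D}|z|^p+\|F\|_{L^p}\|z\|_{L^p}^{p-1}.
\]
By \eqref{poin} with $\psi=|z|^{p/2}$, the first two terms on the right can be absorbed, and $\|z\|_{L^p}\le Ch^2\|F\|_{L^p}$. We conclude by \eqref{ell} with $\rho=h$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T1}]
(a) Put $\phi_0=1$ and $\phi_j=x_j$ for $1\le j\le n$. By the trace theorem in $C^{1,1}$ domains \cite[Theorem 1.5.1.2]{Gr}, there are functions $V_j$ with
\[
V_j=\phi_j,\quad \partial_\nu V_j=-\lambda\phi_j\ \text{ on }\partial D,\qquad \|V_j\|_{W^{2,p}(G)}\le C\kappa .
\]
In particular $\|V_j\|_{C^{1,1/2}(\overline G)}\le C\kappa$. Write $q(V)=\sum_{j=1}^n[V_0,V_j]\cdot e_j$. On $\partial D$ the field $[V_0,V_j]$ has no normal component, and its tangential component is $e_j-\nu_j\nu$. Hence
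\[
q(V)=\sum_{j=1}^n(1-\nu_j^2)=n-1\qquad\text{on }\partial D,
\]
and $|q(V)-(n-1)|\le C\kappa^2h^{1/2}$ in $K=\{0\le s\le h\}$.

Let $z_j$ be given by Lemma \ref{layer} with $F=-(\Delta+k^2)V_j$, so that $\|F\|_{L^p}\le C\kappa^3$. Take a smooth cutoff $\chi$ with $\chi(t)=1$ for $t\le2h$, $\chi(t)=0$ for $t\ge3h$, and $h|\chi'|+h^2|\chi''|\le C$. The functions $v_j=\chi(s)(V_j+z_j)$ satisfy the hypotheses of case (i) of Proposition \ref{runge}. We choose $h=c\kappa^{-8}$ and $\eta=c/\kappa$, so that $Q=C\kappa^{17}$ is allowed. We obtain combinations $u_j$ of size $E$ with
\[
\|u_j-V_j\|_K\le\eta+C\kappa^3h^{1/2}.
\]
Since $q$ is bilinear,
\[
|q(u)-(n-1)|\le C(\kappa\eta+\kappa^4h^{1/2})\qquad\text{in }K.
\]
For $c$ small this is at most $\frac12$, and also $|u_0-1|\le\frac12$ on $\partial D$.

(b) Let $\chi\in C_c^\infty(B_{h/2}(x))$ be a standard cutoff equal to one in $B_{h/4}(x)$, and set
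\[
v(y)=\chi(y)\cos\big(k\xi\cdot(y-x)\big),\qquad v'(y)=k^{-1}\chi(y)\sin\big(k\xi\cdot(y-x)\big).
\]
Then $[v,v'](x)=\xi$ and $\|v\|_{\{x\}}=\|v'\|_{\{x\}}=1$. Apply case (ii) of Proposition \ref{runge} to $v$ and $v'$, with $\eta=1/10$ and the same $Q$. The resulting combinations satisfy $|[u,u'](x)-\xi|\le\frac12$.
\end{proof}

\section{Stability and uniqueness}
We now consider two admissible pairs, and mark with the index $i=1,2$ the objects attached to each. We set $O=G_1\cap G_2$, so that $\delta_O=\min(s_1,s_2)$ in $O$. Given a combination $u^1$ for the first pair, $u^2$ denotes the combination with the same coefficients for the second.

We call $x\in\partial O$ \emph{accessible} if there are $\xi\in S^{n-1}$ and $t_0\in[r_0/8,r_0/4]$ such that
\begin{itemize}
\item $\delta_O(x+t\xi)\ge t/2$ for $0<t\le t_0$;
\item $x+t_0\xi$ is joined to $\partial B_4$ by a path on which $\delta_O\ge r_0/16$.
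\end{itemize}

\begin{proposition}[Stability up to the boundary]\label{bdry}
Assume \eqref{data}. If $u^1$ is a combination of size $E$ and $x$ is accessible, then
\[
|u^1(x)-u^2(x)|+|\nabla u^1(x)-\nabla u^2(x)|\le E\,\omega,\qquad\text{where }\omega=|\log\eps|^{-\theta}.
\]
\end{proposition}

\begin{proof}
The function $w=u^1-u^2$ is a radiating solution in $O$, with $\|w^\infty\|_{L^2}\le E\eps$. By Lemma \ref{direct}, $\|w\|_{C^{1,1/2}(\overline O)}\le E$. For $t\le r_0/16$, Lemma \ref{paths}(a) and the segment in the direction $\xi$ provide a $(t/2,\,C+2\log(1/t))$-path to $x+t\xi$. With $\sigma=|\log\eps|^{1/2}$, Proposition \ref{small} and the H\"older bound give
\[
|w(x)|+|\nabla w(x)|\le E\big(t^{1/2}+t^{-1}e^{-ct^A\sigma}\big).
\]
If $\sigma$ is large we take $t=\sigma^{-1/(2A)}$. Otherwise the claim is trivial.
\end{proof}

\begin{lemma}[Flux inequality]\label{flux}
Let $W$ be a union of components of $O$ which includes the unbounded one. Let $X^i\in W^{1,p}_{\rm loc}(\overline G_i)$ be vector fields with $X^i\cdot\nu_i=0$ on $\partial D_i$. Then
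\[
\Big|\int_{G_1\setminus W}\dv X^1\Big|\le C\sup_{\partial W}|X^1-X^2| .
\]
\end{lemma}

\begin{proof}
For small $t>0$ let $\zeta_i=\min\{1,s_i^+/t\}$. The gradient of $\zeta_i$ equals $t^{-1}\nabla s_i$ on the layer $\{0<s_i<t\}$, whose volume is at most $Ct$, and vanishes almost everywhere else. Since $X^i$ is continuous up to $\partial D_i$ and tangent to it,
\begin{equation}\label{tang}
\int_{G_i}|X^i\cdot\nabla\zeta_i|\to0\qquad\text{as }t\to0 .
\end{equation}
The product $\zeta_1\zeta_2$ vanishes on $\partial W$. Hence $\psi=\zeta_1-\mathbf 1_W\zeta_1\zeta_2$ is Lipschitz. It has compact support, vanishes on $\overline D_1$, and tends boundedly to $\mathbf 1_{G_1\setminus W}$. Integrating by parts,
\[
\Big|\int_{G_1}\psi\dv X^1\Big|
\le\int_{G_1}|X^1\cdot\nabla\zeta_1|+\int_{G_2}|X^2\cdot\nabla\zeta_2|
+\frac1t\int_{W\cap\{s_2<t\}}|X^1-X^2| .
\]
Let $t\to0$, and use \eqref{tang} and the inclusion $\overline W\cap\partial D_2\subset\partial W$.
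\end{proof}

\begin{lemma}[Geometry of nearby obstacles]\label{geom}
Let $\dd=d_H(\overline D_1,\overline D_2)\le r_0/64$. Then $d_H(\partial D_1,\partial D_2)\le\dd$, and
\begin{equation}\label{normals}
|\nabla s_1-\nabla s_2|\le3\sqrt{\dd/r_0}\qquad\text{in }\{|s_1|\le r_0/4\}.
\end{equation}
Every point of $\partial O$ is accessible, and every point of $\partial D_1$ is within $2\dd$ of $\partial O$.
\end{lemma}

\begin{proof}
Clearly $s_2\ge s_1-\dd$ where $s_1>\dd$. This inequality extends to $\{s_1>-r_0\}$: move along the normal to $\partial D_1$ up to the level $s_1=r_0/2$, and use that $s_2$ is $1$-Lipschitz. By symmetry, $|s_1-s_2|\le\dd$ in $\{s_1>-r_0/2\}$ and in $\{s_2>-r_0/2\}$. This proves the first claim. At a point with $|s_1|\le r_0/4$, Taylor's formula gives $|\nabla(s_1-s_2)|\le\dd/t+2t/r_0$ for $0<t\le r_0/8$. The choice $t=\sqrt{\dd r_0}$ gives \eqref{normals}.

By \eqref{normals}, $s_2$ increases with slope at least $\frac12$ along the normals to $\partial D_1$, as long as $|s_1|\le r_0/4$. The last claim follows, since $s_2\ge-\dd$ on $\partial D_1$. If $x\in\partial O$, then $0\le s_i(x)\le\dd$ for $i=1,2$. So the first condition of accessibility holds with $\xi=\nabla s_1(x)$ and $t_0=r_0/8$. The second holds because $\{s_1\ge r_0/8\}$ is path connected and $s_2\ge r_0/16$ there.
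\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T2}]
By Proposition \ref{bdry} and Lemma \ref{direct}, all the combinations given by Theorem \ref{T1} satisfy
\begin{equation}\label{wdiff}
\big|[u^1,u'^1]-[u^2,u'^2]\big|\le E\omega\qquad\text{at accessible points}.
\end{equation}
We may assume that the right side is less than $\frac12$. Otherwise the conclusion is trivial, since its left side is at most $C\kappa$.

\medskip
\emph{Step 1: the obstacles are close.} Let $a=\max_{\overline D_2}s_1$, and suppose that $a\ge h$, where $h$ is as in Theorem \ref{T1}. We claim that there is an accessible point $x\in\partial D_2$ with $s_1(x)\ge h$.

If $a<r_0/2$, let $x$ be a point where the maximum is attained, and let $\xi=\nabla s_1(x)$, $t_0=r_0/4$. We have $s_2\ge s_1-a$ where $s_1>a$. Hence $x\in\partial D_2$ and $\delta_O(x+t\xi)\ge t$. Moreover $\delta_O\ge r_0/4$ on the path connected set $\{s_1\ge a+r_0/4\}$. So $x$ is accessible.

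If $a\ge r_0/2$, join $\partial B_4$ to a point of $\overline D_2$ by a path in $\{s_1\ge r_0/2\}$. Let $y$ be the first point on it with $s_2(y)=r_0/4$, and let $x$ be the point of $\partial D_2$ nearest to $y$. On the segment from $x$ to $y$ we have $s_1\ge r_0/4$. So $s_1(x)\ge h$, and $x$ is accessible with $\xi=\nu_2(x)$ and $t_0=r_0/4$.

At this point $x$, Theorem \ref{T1}(b) gives combinations with $\Re\,[u^1,u'^1]\cdot\nu_2\ge\frac12$. But $[u^2,u'^2]\cdot\nu_2=0$ by \eqref{wr}. This contradicts \eqref{wdiff}, so $a<h$. Exchanging the two obstacles, we get
\[
\dd=d_H(\overline D_1,\overline D_2)<h\le r_0/64 .
\]
By Lemma \ref{geom}, all points of $\partial O$ are now accessible.

\medskip
\emph{Step 2: the region between them is small.} Let $u_0^1,\dots,u_n^1$ be given by Theorem \ref{T1}(a) for the first pair, and set
\[
X^i=\sum_{j=1}^nx_j\,[u_0^i,u_j^i],\qquad i=1,2 .
\]
By \eqref{wr}, $X^i$ is tangent to $\partial D_i$, and $\dv X^1=\sum_j[u_0^1,u_j^1]\cdot e_j$. By Step 1, the set $G_1\setminus O=\overline D_2\setminus\overline D_1$ lies in $\{0<s_1<h\}$, where $\Re\dv X^1\ge\frac12$. Lemma \ref{flux} with $W=O$ and \eqref{wdiff} give
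\[
|D_2\setminus D_1|\le E\omega .
\]
The same bound holds for $|D_1\setminus D_2|$. One of the obstacles, say $D_2$, has a point $x$ in its closure at distance $\dd$ from the other. This point lies in the closure of a ball of radius $r_0$ contained in $D_2$. Hence
\[
c\,\dd^n\le|B_\dd(x)\cap D_2|\le|D_2\setminus D_1| .
\]
We conclude that $d_H(\partial D_1,\partial D_2)\le\dd\le E\omega^{1/n}$.

\medskip
\emph{Step 3: the impedance.} Let $x\in\partial D_1$, and let $x'$ be the nearest point of $\partial D_2$. Then $|x-x'|\le\dd$, and $|\nu_1(x)-\nu_2(x')|\le C\sqrt\dd$ by \eqref{normals}. There is an accessible point within $2\dd$ of $x$. Proposition \ref{bdry} and Lemma \ref{direct} therefore give
\[
|u_0^1(x)-u_0^2(x')|+|\partial_{\nu_1}u_0^1(x)-\partial_{\nu_2}u_0^2(x')|\le E(\omega+\sqrt\dd).
\]
By the two boundary conditions,
\[
\big(\lambda_1(x)-\lambda_2(x')\big)u_0^1(x)
=\partial_{\nu_2}u_0^2(x')-\partial_{\nu_1}u_0^1(x)+\lambda_2(x')\big(u_0^2(x')-u_0^1(x)\big).
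\]
Since $|u_0^1(x)|\ge\frac12$ and $\lambda_2$ is Lipschitz, we obtain $|\lambda_1(x)-\lambda_2(x)|\le E\omega^{1/(2n)}$. The same argument applies on $\partial D_2$. Replacing $\theta$ by $\theta/(2n)$ completes the proof.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{C}]
For the first statement, take an $m_0$-dense set with at most $Cm_0^{n-1}$ elements, and let $\eps\to0$ in Theorem \ref{T2}.

Now let $n=2$, and let $\D$ consist of $N$ distinct directions. In the proof of Proposition \ref{runge}, consider only those $\ell$ for which $F=0$ on $\D$. By \eqref{Lam}, the function $\vartheta\mapsto F(\cos\vartheta,\sin\vartheta)$ is entire, and it is bounded by $E$ in the strip $|\Im\vartheta|\le1$. It has $N$ zeros within distance $\pi$ of any real point. Mapping the strip to a disc and dividing by the Blaschke product of these zeros, we get $|F|\le Ee^{-cN}$ on $S^1$.

For $N\ge CQ^A$ this replaces \eqref{sample} and gives $|\ell(v)|\le\eta/2$. Thus $v$ is within $\eta$ of the span of the fields $u(\cdot;d)$, $d\in\D$. It follows that Theorem \ref{T1} holds, though with no bound on the size of the combinations.

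No such bound is needed when the far fields coincide. In that case $u^1=u^2$ in the unbounded component of $O$, by Rellich's lemma and unique continuation. Its closure contains every accessible point. So Steps 1--3 above hold with $\omega=0$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T3}]
In this proof $k\le1$, and the constants depend only on $r_0$. Let $w=u(\cdot;d)-e^{ikd\cdot x}$, so that $\|\partial_\nu w\|_{C^{0,1}(\partial D)}\le Ck$. For $n=3$, \eqref{hankel} shows that $r^2\|w(r\,\cdot)\|^2$ is nonincreasing. Hence
\[
\Re\int_{\partial B_4}\overline w\,\partial_rw\le-\frac14\int_{\partial B_4}|w|^2 .
\]
Green's formula in $\Omega=G\cap B_4$ then gives
\[
\int_\Omega|\nabla w|^2+\frac14\int_{\partial B_4}|w|^2\le k^2\int_\Omega|w|^2+Ck\|w\|_{L^2(\partial D)} .
\]
The sets $\Omega$ are connected and uniformly Lipschitz. So the Poincar\'e, trace and Sobolev inequalities hold in them with uniform constants, see \cite{BC} for the first. For small $k$ we deduce $\|w\|_{L^6(\Omega)}\le C\|w\|_{H^1(\Omega)}\le Ck$. Since $p=6$, \eqref{ell} gives $|w|\le Ck$ in $G\cap\overline B_1$. Thus, if $k\le k_1$,
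\[
\Re u(\cdot;d)\ge\tfrac12\qquad\text{in }G\cap\overline B_1 .
\]

Suppose that $D_1$ and $D_2$ have the same far field pattern, and let $W$ be the unbounded component of $O$. The fields $X^i=-\nabla u_i(\cdot;d)$ are tangent to $\partial D_i$ and agree on $\overline W$. Moreover $\Re\dv X^1\ge k^2/2$ in $G_1\setminus W\subset\overline B_1$. By Lemma \ref{flux}, $G_1\setminus W$ has zero volume. It contains the open set $D_2\setminus\overline D_1$, so $D_2\subset D_1$. By symmetry, $D_1=D_2$.
\end{proof}

\end{document}
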